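\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathbb B}
\newcommand{\fo}{\mathfrak o}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\UU}{U}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\Nrd}{Nrd}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
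\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\title[Theta congruences and congruence kernels]{Theta congruences and congruence kernels for division algebras ramified at many primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider an arithmetic lattice in $\SU(n-1,1)$, $n\ge4$, defined by a division algebra of degree $n$ over an imaginary quadratic field. We show that if every nonzero local invariant is $\pm1/n$, then the congruence kernel is infinite, as Serre conjectured. The number of ramified primes is arbitrary. The congruence subgroups of these lattices have finite abelianization, but for almost all $\ell$ their first homology mod $\ell$ grows like a power of the index in suitable towers. We prove the same over a class of CM fields.

The homology classes come from theta series mod $\ell$. We move these to the division algebra one ramified prime at a time, using $p$-adic uniformization and supersingular points alternately.
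\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In \cite{Kaz}, Kazhdan used theta series to construct congruence subgroups of $\SU(n-1,1)$ with positive first Betti number. This method shows that the lattices attached to Hermitian forms over CM fields have infinite congruence kernel, which Serre \cite{Ser} conjectured for all groups of rank one. The other arithmetic lattices in $\SU(n-1,1)$ come from noncommutative division algebras, and they have no such theta series. In fact, if $n\ge 3$ and the algebra has degree $n$ and remains division at some finite place, then every congruence subgroup has finite abelianization \cite{Cl2}.

In this paper, we show that theta series do reach many of these lattices once they are reduced mod $\ell$.

Let $E/F$ be a CM extension, and let $D$ be a central simple $E$-algebra of degree $n$ with an involution $*$ of the second kind over $F$. Put
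\[ G=\SU(D,*)=\{g\in D : gg^*=1,\ \Nrd g=1\}. \]
Suppose $G$ is $\SU(n-1,1)$ at one real place and compact at the others. For a congruence subgroup $\Gamma\subset G(F)$, the congruence kernel $C(G)$ is the kernel of the map from the profinite completion of $\Gamma$ to $G(\A_f)$. One says that $G$ has the congruence subgroup property if $C(G)$ is finite.

Our result is simplest to state over $\Q$.

\begin{thma}[see Theorem \ref{thm:main}]
Let $n\ge4$, let $E$ be imaginary quadratic, and let $D$ be a division algebra with $G(\R)\simeq\SU(n-1,1)$. Suppose $D$ is ramified exactly above the primes $p_1,\dots,p_s$, and that all its nonzero local invariants are $\pm1/n$. Then $C(G)$ is infinite. More precisely, if $\ell$ is a prime not dividing $\prod_j p_j(p_j^n-1)$, then
\begin{enumerate}
\item[(i)] $C(G)$ surjects onto an infinite product of copies of $\Z/\ell\Z$;
\item[(ii)] there are $c>0$ and a strictly decreasing sequence of congruence subgroups $\Gamma\supset\Gamma_1\supset\Gamma_2\supset\cdots$ such that, for large $m$,
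\[ \dim H^1(\Gamma_m,\F_\ell)\ge c\,[\Gamma:\Gamma_m]^{1/(n+1)}. \]
\end{enumerate}
\end{thma}

For instance, one may take $E=\Q(i)$, $n=5$ and $\ell=7$, with $D$ having invariants $1/5$ and $-1/5$ at the two places above each of $5$, $13$ and $17$.

We have not found in the literature any lattice in $\SU(n-1,1)$ from a division algebra of degree $n\ge3$ whose congruence kernel is shown to be finite or infinite. By \cite{Cl2}, the classes in (ii) all come from torsion in $H_1(\Gamma_m,\Z)$. Torsion in the cohomology of the associated Shimura varieties has been studied by Boyer \cite{Boy}, who used the Newton stratification to restrict the Hecke eigenvalues that can occur in it.

The proof has two parts. We first construct suitable mod $\ell$ forms when $D$ is a matrix algebra. We then introduce the ramified primes one by one.

For the first part, let $v$ be a place of $F$ split in $E$, with residue field of size $q_v$. The component at $v$ of a theta lift from $\UU(1)$ is a space of homogeneous functions on $F_v^n\setminus\{0\}$. By choosing the character of $\UU(1)$, we can make the homogeneity character trivial mod $\ell$. The reduction of the theta lift then contains
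\[ \pi=C^\infty(\PP^{n-1}(F_v),\bar\F_\ell)/\{\text{constants}\}. \]
We can arrange this at any finite set of split places prime to $\ell$.

For the second part, we consider both groups as above and groups compact at infinity. A mod $\ell$ form means a class in $H^1$ in the first case, and an algebraic modular form in the second. A \emph{switch} at $v$ passes from one case to the other, and changes the invariants of $D$ above $v$ from $0$ to $\pm1/n$. Informally, our transfer result over $\Q$ is the following.

\begin{thmb}[see Propositions \ref{prop:drinfeld} and \ref{prop:ss}]
Let $G'$ be a switch of $G$ at $v$, and suppose $\ell\nmid q_v(q_v^n-1)$. For a suitable identification $G(F_v)\simeq\SL_n(F_v)$, mod $\ell$ forms on $G$ of type $\pi$ at $v$ transfer to nonzero mod $\ell$ forms on $G'$, provided they are not invariant at an auxiliary place.
\end{thmb}

When $G$ is compact at infinity, the transfer comes from $p$-adic uniformization. This alone would treat only one ramified prime. To continue, we must return from $H^1$ of a ball quotient to functions on a finite set. We restrict the class to the curves of \'etale height at most one in the special fiber at $v$, and show that it vanishes on each curve. It therefore only records how the curves are glued at the supersingular points, and this gives the required function. For $\GL(2)$, the idea of comparing these two kinds of special fiber is Ribet's \cite{Ri2}.

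We do not settle Serre's conjecture for all lattices in $\SU(n-1,1)$. We say nothing about other local invariants, and for $F\ne\Q$ we need the splitting hypothesis in Theorem \ref{thm:main}.

The paper is organized as follows. Section \ref{sec:global} defines the spaces of forms, and Section \ref{sec:local} contains two local lemmas. We reduce theta series mod $\ell$ in Section \ref{sec:theta}, prove the two transfers in Section \ref{sec:switch}, and deduce the main theorem in Section \ref{sec:main}.

\subsection*{Notation}
Throughout, $n\ge4$, $F$ is totally real, $E_0$ is imaginary quadratic and $E=E_0F$. We write $\A_f$ for the finite adeles of $F$, and $\A_f^v$ for those away from $v$. We put $G_v=G(F_v)$ and $G_T=\prod_{v\in T}G_v$. A finite place of $F$ is \emph{split} if it splits in $E$, and \emph{admissible} if its residue characteristic splits in $E_0$. We fix a prime $\ell$ and put $k=\bar\F_\ell$.

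\section{Forms of infinite level}\label{sec:global}

\subsection{Inner forms}
Fix a real place $\infty_1$ of $F$. We call $G=\SU(D,*)$ \emph{definite} if it is compact at all real places. We call it \emph{hyperbolic} if it is $\SU(n-1,1)$ at $\infty_1$ and compact at the other real places. Let $\Ram(G)$ be the set of places of $F$ above which $D$ ramifies. These places are split, and the two invariants above each of them sum to zero.

If $v\notin\Ram(G)$ is split and $w\mid v$, then $D_w=\End(V_w)$ for an $n$-dimensional $F_v$-vector space $V_w$, and $G_v=\SL(V_w)$. The conjugate place $\bar w$ gives the dual representation of $G_v$.

For such a $v$, we say $G'=\SU(D',*)$ is a \emph{switch of $G$ at $v$} if
\begin{itemize}
\item one of $G$, $G'$ is definite and the other is hyperbolic;
\item $D'$ has invariants $\pm1/n$ above $v$;
\item $(D,*)$ and $(D',*)$ are $E$-linearly isomorphic at every other finite place.
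\end{itemize}

\begin{lem}\label{lem:forms}
If $G'$ is definite or hyperbolic and has invariants $\pm1/n$ above $v$, then it is a switch at $v$ of some $G$. Given $G$ and $w\mid v$, the pair $(D',*)$ is determined up to $E$-linear isomorphism by the invariant of $D'_w$.
\end{lem}

\begin{proof}
We use the classification of inner forms of unitary groups \cite[\S2]{Cl1}. The pair $(D,*)$ is determined by its localizations. For odd $n$ there is no obstruction to prescribing them. For even $n$ there is one obstruction in $\Z/2\Z$, which is a sum of local terms. Changing the signature from $(n,0)$ to $(n-1,1)$ changes one term, and changing an invariant from $0$ to $\pm1/n$ changes another. The sum is thus unchanged.
\end{proof}

\subsection{Spaces of forms}
For a compact open subgroup $K\subset G(\A_f)$, put $\Gamma_K=G(F)\cap K$. For a ring $R$, define
\[ H_K(G,R)=\begin{cases}\{f:G(F)\backslash G(\A_f)/K\to R\}&\text{if $G$ is definite,}\\ \Hom(\Gamma_K,R)&\text{if $G$ is hyperbolic.}\end{cases} \]
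Then $H(G,R)=\varinjlim_K H_K(G,R)$ is a smooth representation of $G(\A_f)$. In the hyperbolic case, $G(F)$ is dense in $G(\A_f)$ by strong approximation, and the action extends the conjugation action of $G(F)$. In that case $C(G)$ is the intersection of the profinite completions $\hat\Gamma_K$, so
\begin{equation}\label{eq:kernel}
H(G,k)=\Hom_{\mathrm{cont}}(C(G),k).
\end{equation}

We will need to discard forms that come from connected components or from congruence quotients. Fix an auxiliary split place $v_0$ of residue characteristic $p_0\ne\ell$. All our groups will be split at $v_0$, and we never switch at a place above $p_0$. Let $J\subset G_{v_0}$ be an open pro-$p_0$ subgroup. For a smooth $\Z[1/p_0][J]$-module $M$, let $M^\flat$ be the kernel of the averaging projector $e_J$. The functor $M\mapsto M^\flat$ is exact, and it kills modules on which $J$ acts trivially. When we apply it at finite level, we always take $K=K_{v_0}K^{v_0}$ with $K_{v_0}$ normal in $J$.

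\begin{lem}\label{lem:descent}
The map $H_K(G,k)^\flat\to(H(G,k)^\flat)^K$ is an isomorphism.
\end{lem}

\begin{proof}
This is clear if $G$ is definite. Otherwise $\hat\Gamma_K/C(G)=K$, and we have an exact sequence
\[ 0\to H^1(K,k)\to H_K(G,k)\to H(G,k)^K\to H^2(K,k). \]
Since $K_{v_0}$ is pro-$p_0$, we have $H^i(K,k)=H^i(K^{v_0},k)$, on which $J$ acts trivially.
\end{proof}

For a vector space $V$ over a nonarchimedean local field, let $\PP(V)$ be its set of lines, and put
\[ \pi(V)=C^\infty(\PP(V),k)/k. \]
Write $\pi_w=\pi(V_w)$. From now on, $T$ denotes a finite set of split places, prime to $\ell$ and outside $\Ram(G)\cup\{v_0\}$, together with a choice of $w\mid v$ for each $v\in T$. Put $\Pi_T=\bigotimes_{v\in T}\pi_w$.

\begin{defn}
We say $G$ \emph{carries} $\Pi_T$ if there is a $G_T$-equivariant map $\Pi_T\to H(G,k)$ whose image is not fixed pointwise by $G_{v_0}$.
\end{defn}

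The group $G_{v_0}$ is generated by its open pro-$p_0$ subgroups. Composing with $1-e_J$, we see that $G$ carries $\Pi_T$ if and only if there is a nonzero $G_T$-map $\Pi_T\to H(G,k)^\flat$ for some $J$. Also $\pi_w$ extends to $\GL(V_w)$. Hence the notion is unaffected if our local identifications are changed by conjugation by $\GL(V_w)$.

\section{Local representations}\label{sec:local}

Let $L$ be a finite extension of $\Q_p$ with $p\ne\ell$. Let $\fo$ be its ring of integers, $\varpi$ a uniformizer and $q$ the size of the residue field. Let $V=L^n$. For nonzero $x\in V$, let $P_x\subset\SL(V)$ be the stabilizer of the vector $x$.

\begin{lem}\label{lem:local}
\begin{enumerate}
\item[(a)] Fix an Iwahori subgroup of $\GL(V)$. Over any coefficient ring, $C^\infty(\PP(V))$ is generated under $\SL(V)$ by finitely many Iwahori-fixed vectors.
\item[(b)] If $\ell\nmid q^n-1$, then $\pi(V)$ has no nonzero $P_x$-invariant linear form.
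\end{enumerate}
\end{lem}

\begin{proof}
(a) For lattices $\Lambda'\subset\Lambda$ of index $q$, consider the set of lines spanned by vectors in $\Lambda\setminus\Lambda'$. Every fiber of $\PP(V)\to\PP^{n-1}(\fo/\varpi^m)$, $m \ge 1$, has this form. So the characteristic functions of these sets span. Up to scaling and the action of $\SL(V)$, the pair $(\Lambda,\Lambda')$ is one of the $n$ consecutive pairs in the lattice chain fixed by the Iwahori subgroup.

(b) Such a form is a $P_x$-invariant $k$-valued distribution $\delta$ on $\PP(V)$ of total mass zero. Let $y$ be a nonzero linear form with $y(x)=0$. The transvections $u\mapsto u+y(u)z$, for $z\in\ker y$, lie in $P_x$ and act simply transitively on the chart $\{y\ne0\}$. Hence on this chart $\delta=c_y\,d_y$, where $d_y$ is a $k$-valued Haar measure.

Let $y'$ be another linear form vanishing at $x$, not proportional to $y$. On the overlap of the two charts, $d_{y'}$ is a nonzero constant times $|y/y'|^n d_y$. The function $|y/y'|^n$ is not constant in $k$, so $c_y=c_{y'}=0$. These charts cover the complement of the point $[x]$. Thus $\delta$ is a multiple of the point mass at $[x]$, and it vanishes because its total mass is zero.
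\end{proof}

The next lemma is only needed for the growth estimate. Let $K(m)\subset\SL_n(\fo)$ be the principal congruence subgroup of level $\varpi^m$.

\begin{lem}\label{lem:growth}
Let $W$ be a smooth $k$-representation on which $\SL_n(L)$ acts nontrivially. Then there is $c>0$ such that $\dim W^{K(m)}\ge c\,q^{m(n-1)}$ for large $m$.
\end{lem}

\begin{proof}
Let $N\simeq L^{n-1}$ be the unipotent subgroup with entries in the first row, and let $N_a\subset N$ correspond to $\varpi^a\fo^{n-1}$. The conjugates of $N$ generate $\SL_n(L)$, so $N$ acts nontrivially. Hence some $N_a$ acts on a nonzero vector $f$ by a nontrivial character. Say $f$ is fixed by $K(r)$.

Let $t=\mathrm{diag}(\varpi^{n-1},\varpi^{-1},\dots,\varpi^{-1})$. Then $t^jf$ is fixed by $K(r+nj)$, and $N_{a+nj}$ acts on it nontrivially. So for large $j$, the space $W^{K(r+nj)}$ contains a character of $N_0$ which is nontrivial on $N_{a+nj}$. It also contains all conjugates of this character under $\SL_{n-1}(\fo)$, and there are at least $q^{(a+nj)(n-1)}$ of these. The lemma follows since $\dim W^{K(m)}$ is nondecreasing in $m$.
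\end{proof}

\section{Theta congruences}\label{sec:theta}

In this section $G$ is definite or hyperbolic with $\Ram(G)=\emptyset$. Thus $G=\SU(V)$ for a Hermitian space $V$ of dimension $n$ over $E$. Our aim is the following.

\begin{prop}\label{prop:seed}
If $\Ram(G)=\emptyset$, then $G$ carries $\Pi_T$ for every $T$.
\end{prop}

\subsection{Theta lifts from $\UU(1)$}
We recall the facts we need in characteristic zero. There is a unitary Hecke character $\mu$ of $E$, with $\mu|\cdot|_E^{1/2}$ algebraic, which has the following property. For every finite order character $\chi$ of $\UU(1)(F)\backslash\UU(1)(\A_f)$, there is an irreducible Weil representation $\omega=\bigotimes\omega_v$ of $\UU(V)(\A_f)$, with central character $\chi$, such that:
\begin{enumerate}
\item[(W1)] there is a nonzero $G(\A_f)$-map $\theta:\omega\to H(G,\C)$;
\item[(W2)] if $v$ is split, then $\omega_v$ is unitarily induced from the character $(\nu\circ\det)\otimes\chi_v\nu^{1-n}$ of $\GL_{n-1}\times\GL_1$, where $\nu$ is a component of $\mu$ above $v$.
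\end{enumerate}

For (W2), see the proof of \cite[Lemma D.1]{Liu}. In the hyperbolic case, \cite[Proposition 4.13]{Liu} says that $H^1$ of the (compactified) Shimura variety of $\UU(V)$ is a direct sum of such representations, with $\mu$ of weight one and $\chi$ arbitrary. Restricting to the identity component gives (W1).

In the definite case, choose $\mu$ so that the Gaussian is invariant at infinity, and take the usual theta lift. Its nonvanishing follows from the Rallis inner product formula in the convergent range of the Siegel--Weil formula (see \cite{Li}). Indeed, the square of the norm of the lift of $\bigotimes f_v$ is a nonzero multiple of
\[ \prod_v\int_{\UU(1)(F_v)}\langle zf_v,f_v\rangle\,\chi_v(z)^{-1}\,dz, \]
and this product converges absolutely because $n>2$. At finite places the factors are nonzero for suitable $f_v$, because $V_v$ is isotropic. Restricting the lift to $G(\A_f)$ gives (W1).

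For a split place $v$, a place $w\mid v$ and a character $\eta$ of $F_v^\times$, put
\[ I_w(\eta)=\{f\in C^\infty(V_w\setminus\{0\}) : f(tx)=\eta(t)f(x)\text{ for }t\in F_v^\times\}. \]
The two blocks in (W2) may be taken in either order. So for either choice of $w$ we have
\begin{equation}\label{eq:eta}
\omega_v|_{G_v}\simeq I_w(\eta_v),\qquad \eta_v=|\cdot|^{-n/2}(\chi_v\nu^{-n})^{\pm1},
\end{equation}
where the sign depends on $w$.

\subsection{Reduction mod $\ell$}
We need a version of Ihara's lemma. It is deduced from the congruence subgroup property in higher rank by the argument used for $\SL(2)$ in \cite{Ri1}.

\begin{lem}\label{lem:ihara}
Suppose $\Ram(G)=\emptyset$ and $v\ne v_0$ is split. Then $H(G,k)^\flat$ has no nonzero $G_v$-fixed vector.
\end{lem}

\begin{proof}
Let $\alpha\in H(G,k)^\flat$ be fixed by $G_v$. It suffices to show that $\alpha$ is fixed by $G(\A_f)$. If $G$ is definite, this is strong approximation.

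Suppose $G$ is hyperbolic. Choose a compact open subgroup $K^v\subset G(\A_f^v)$ fixing $\alpha$, and put $\Delta=G(F)\cap K^v$. As $\Delta$ is dense in $G_v$, it acts on the building of $G_v$ with a chamber as strict fundamental domain. The building is simply connected, so $\Delta$ is the colimit of the stabilizers $\Gamma_{K_\sigma K^v}$ of the faces $\sigma$ of this chamber \cite[II.12]{BH}. Here $K_\sigma$ is the parahoric subgroup attached to $\sigma$. By Lemma \ref{lem:descent}, $\alpha$ comes from a unique element of each $\Hom(\Gamma_{K_\sigma K^v},k)^\flat$. By uniqueness these homomorphisms are compatible, so they extend to $\Delta$.

Thus $\alpha$ is in the image of the $G(F)$-equivariant restriction map
\[ \Hom_{\mathrm{cont}}(C^\Sigma,k)=\varinjlim_{K^v}\Hom(G(F)\cap K^v,k)\to H(G,k), \]
where $\Sigma$ consists of $v$ and the infinite places, and $C^\Sigma$ is the $\Sigma$-congruence kernel. For the special unitary group of a Hermitian form in at least four variables over a quadratic extension, $C^\Sigma$ is central as soon as the $\Sigma$-rank is at least two \cite[Theorem 9.24]{PR}. Hence $\alpha$ is fixed by $G(F)$, and so by $G(\A_f)$.
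\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:seed}]
Fix an isomorphism $\C\simeq\bar\Q_\ell$. For $v\in T$, the characters $|\cdot|^{1/2}$ and $\nu$ take values in $\ell$-adic units, and their reductions have finite order. So we may choose $\chi_v$ of finite order such that the character $\eta_v$ in \eqref{eq:eta} has trivial reduction. By \cite[Chapter X]{AT}, there is a finite order Hecke character of $E$ with prescribed finite order components at the places above $T$. Restricting such a character to $\UU(1)$, we obtain a global $\chi$ with the chosen components $\chi_v$.

The $G_{v_0}$-coinvariants of $\omega_{v_0}$ vanish, so $\omega_{v_0}$ is the sum of the spaces $\ker e_J$ as $J$ varies. Therefore we can find $J$, and a vector $y\in\bigotimes_{v\notin T}\omega_v$ killed by $e_J$, such that $x\mapsto\theta(x\otimes y)$ is a nonzero map
\[ \varphi:\bigotimes_{v\in T}I_w(\eta_v)\to H(G,\C)^\flat. \]
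Let $K^T$ be a level away from $T$ which fixes $y$.

Let $\cO$ be the ring of integers of a finite extension of $\Q_\ell$ containing the values of the $\eta_v$, and let $\lambda$ be a uniformizer. Put
\[ M=\varinjlim_{K_T}H_{K_TK^T}(G,\cO)^\flat, \]
where $K_T\subset G_T$ runs over compact open subgroups of pro-order prime to $\ell$. The terms are finite free $\cO$-modules, and the transition maps are split injective. We have $M\otimes_\cO\C=(H(G,\C)^\flat)^{K^T}$. By Lemma \ref{lem:descent}, $M/\lambda M$ embeds in $H(G,k)^\flat$.

Let $I$ be the tensor product of the modules of $\cO$-valued functions in the $I_w(\eta_v)$. Then
\[ I/\lambda I=\bigotimes_{v\in T}C^\infty(\PP(V_w),\cO/\lambda). \]
This is finitely generated under $G_T$ by Lemma \ref{lem:local}(a). Applying Nakayama's lemma to the invariants under each $K_T$, we see that $I$ is finitely generated too. Consequently we may take $\varphi$ to be defined over $\cO[1/\ell]$, and scale it so that $\varphi(I)$ lies in $M$ but not in $\lambda M$. Reduction gives a nonzero map
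\[ \bigotimes_{v\in T}C^\infty(\PP(V_w),k)\to H(G,k)^\flat. \]
By Lemma \ref{lem:ihara}, it kills every pure tensor having a constant factor. Hence it factors through $\Pi_T$.
\end{proof}

\section{Switching invariants}\label{sec:switch}

In this section $v\notin T$ is an admissible place, of residue characteristic $p$, and $q=q_v$. We assume
\[ \ell\nmid q(q^n-1). \]
Let $G'$ be a switch of $G$ at $v$. We identify $G(\A_f^v)$ with $G'(\A_f^v)$. We write $\tilde G$ and $\tilde G'$ for the groups of unitary similitudes with rational multiplier, regarded as groups over $\Q$, and $\B$ for the complex ball of dimension $n-1$.

\subsection{From definite to hyperbolic groups}

\begin{prop}\label{prop:drinfeld}
Suppose $G$ is definite. There is a place $w\mid v$, independent of $T$, such that if $G$ carries $\pi_w\otimes\Pi_T$ then $G'$ carries $\Pi_T$.
\end{prop}

\begin{proof}
Let $\Omega$ be Drinfeld's space over $F_v$, the complement of the rational hyperplanes in $\PP^{n-1}$. These hyperplanes are parametrized by $\PP(V_w)$ for one of the places $w\mid v$. For small compact open $K\subset G(\A_f^v)$, the group $\Delta_K=G(F)\cap K$ is a torsion-free cocompact lattice in $G_v$. By strong approximation,
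\[ Y_K:=G(F)\backslash(\Omega\times G(\A_f^v)/K)=\Delta_K\backslash\Omega. \]
This is a tower of smooth projective varieties over $F_v$, with an action of $G(\A_f^v)$ defined over $F_v$. A bar will denote base change to $\C_p$.

The uniformization theorem (\cite[Theorem 6.50]{RZ2}, \cite{Var}) describes the Shimura variety of $\tilde G'$, with maximal level at $v$, as a disjoint union of quotients of $\bar\Omega$, equivariantly away from $v$. In particular it identifies $(\bar Y_K)_K$ with a tower of connected components of this Shimura variety. Over $\C$, such a tower is $(\Gamma_{G'_vK}\backslash\B)_K$, after we conjugate the identification of $G(\A_f^v)$ with $G'(\A_f^v)$ by an adelic point of $\tilde G'$. Hence, by Lemma \ref{lem:descent}, we have an equivariant injection
\begin{equation}\label{eq:unif}
\varinjlim_K H^1(\bar Y_K,k)^\flat\hookrightarrow H(G',k)^\flat.
\end{equation}

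By \cite[\S3]{SS}, which applies to \'etale cohomology by \cite{dJP}, the group $H^1(\bar\Omega,\mu_\ell)$ is the space of $\F_\ell$-valued distributions of total mass zero on $\PP(V_w)$. The identification comes from the Kummer classes of ratios of $F_v$-rational linear forms, so the Galois group of $F_v$ acts trivially on this space. Frobenius reciprocity gives
\[ H^1(\bar\Omega,\F_\ell)^{\Delta_K}\otimes k=\Hom_{G_v}(\pi_w,H(G,k)^K)(-1). \]
The covering $\Omega\to Y_K$ gives a Galois-equivariant exact sequence
\[ 0\to H^1(\Delta_K,k)\to H^1(\bar Y_K,k)\to\Hom_{G_v}(\pi_w,H(G,k)^K)(-1)\to H^2(\Delta_K,k). \]
A geometric Frobenius element acts trivially on the two group cohomology terms, and by $q\ne1$ on the $\Hom$ term. So its $q$-eigenspace in $H^1(\bar Y_K,k)$ maps isomorphically onto the $\Hom$ term. These isomorphisms commute with $G(\A_f^v)$. Since $\pi_w$ is finitely generated, they combine with \eqref{eq:unif} to give an equivariant injection
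\[ \Hom_{G_v}(\pi_w,H(G,k)^\flat)\hookrightarrow H(G',k)^\flat. \]
The proposition follows.
\end{proof}

\subsection{From hyperbolic to definite groups}

\begin{prop}\label{prop:ss}
Suppose $G$ is hyperbolic. There is a place $w\mid v$, independent of $T$, such that if $G$ carries $\pi_w\otimes\Pi_T$ then $G'$ carries $\Pi_T$.
\end{prop}

The proof occupies the rest of this section.

\subsubsection{The special fiber}
Let $u\mid v$ be the place at which $D'$ has invariant $1/n$. Put $L=E_u$, with ring of integers $\fo$ and uniformizer $\varpi$. Since $p$ splits in $E_0$, the finite adelic points of $\tilde G$ form a product $\GL_n(L)\times\tilde G^u$, where $\tilde G^u$ contains $G(\A_f^v)$ and a multiplier factor $\Q_p^\times$.

Let $K\subset\tilde G^u$ be a small compact open subgroup containing $\Z_p^\times$. Harris and Taylor construct $\fo$-schemes $X_m=X_{K,m}$ for $m\ge0$. The generic fiber of $X_m$ is a finite union of copies of the Shimura variety of $\tilde G$, with principal level $\varpi^m$ at $u$ and level $K$ elsewhere. We write $X_{m,\bar\eta}$ and $\bar X_m$ for the geometric generic and special fibers.

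We use the following facts from \cite[Chapters III--V]{HT} and \cite[\S3]{TY}. Those references put further conditions on the algebra away from $u$. These conditions play no role in the statements below, except in ensuring properness.

\begin{enumerate}
\item[(G1)] The scheme $X_0$ is smooth of relative dimension $n-1$, and it has a one-dimensional Barsotti--Tate $\fo$-module $\cG$ of height $n$. The scheme $X_m$ classifies Drinfeld level structures on $\cG$. It is regular, and finite flat over $X_0$. The group $\GL_n(L)\times\tilde G^u$ acts on the tower.

\item[(G2)] Let $\bar X^{(h)}\subset\bar X_0$ be the reduced locus where $\cG$ has \'etale height $h$, for $0\le h\le n-1$. It is smooth of pure dimension $h$, and $\bar X^{\le h}=\bigcup_{i\le h}\bar X^{(i)}$ is closed. Up to a universal homeomorphism, the preimage of $\bar X^{(h)}$ in $\bar X_m$ is finite \'etale over $\bar X^{(h)}$, being a disjoint union of Igusa varieties of the first kind.

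\item[(G3)] Each point of $S=\bar X^{(0)}$ has one preimage in $\bar X_m$. Let $C_m\subset\bar X_m$ be the reduced preimage of $\bar X^{\le1}$, and let $V$ be the dual of the space $L^n$ on which level structures are defined. For $x\in\PP(V)$, let $C_{m,x}\subset C_m$ be the closed locus where the level structure kills the hyperplane given by $x$. It depends only on the image of $x$ in $\PP_m=\PP^{n-1}(\fo/\varpi^m)$. The curves $C_{m,x}$, for $x\in\PP_m$, cover $C_m$. Each surjects onto $C_0$ and contains $S$, and they are disjoint outside $S$.

\item[(G4)] The parabolic subgroup fixing $x$ acts on the tower $(C_{m,x})_m$ through its $\GL_1$ block and the valuation of the determinant of its $\GL_{n-1}$ block. In particular $P_x$ acts trivially on this tower.

\item[(G5)] The map $X_1\to X_0$ factors through the model $X_{\mathrm{Iw}}$ of Iwahori level, which is strictly semistable and finite over $X_0$. It classifies chains of $n$ isogenies of degree $q$ with composite $\varpi$. Its special fiber is the union of the smooth divisors $Z_1,\dots,Z_n$, where $Z_i$ is the locus on which the $i$-th isogeny has connected kernel.

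\item[(G6)] The endomorphism algebra of a point of $S$, with its Rosati involution, is definite, agrees with $(D,*)$ at the finite places other than $v$, and has invariant $1/n$ at $u$ (see also \cite[Theorem 6.30]{RZ2}). By Lemma \ref{lem:forms} it is $(D',*)$. Each orbit map from $G(\A_f^v)$ to $S_\infty=\varprojlim_K S$ factors through $G'(F)\backslash G'(\A_f^v)$, for the identification given by the level structure.
\end{enumerate}

Suppose first that $F\ne\Q$ or $D\not\simeq M_n(E)$. Then $X_0$ is projective, and the strata $\bar X^{(h)}$ are affine \cite{Ito}. We recall the reason. On the complex fiber, the line bundle $\omega_\cG$ is numerically a positive multiple of the ample Hodge bundle, so $\omega_\cG$ is also ample on $\bar X_0$. The leading coefficient of $[\varpi]$ is a section of a positive power of $\omega_\cG$ on $\bar X^{\le h}$, and its nonvanishing locus is $\bar X^{(h)}$.

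If $F=\Q$ and $D\simeq M_n(E)$, then $\bar X_0$ has a projective minimal compactification \cite{Lan}. Its boundary is finite and lies in the ordinary stratum, so $\bar X^{\le n-2}$ is still projective. The $\bar X^{(h)}$ are the Ekedahl--Oort strata, and the corresponding strata of the minimal compactification are affine \cite{Box}. Thus $\bar X^{(h)}$ is affine for $h\le n-2$, and so is the union $U^*$ of $\bar X^{(n-1)}$ with the boundary.

In both cases, for $X=X_m$ or $X_{\mathrm{Iw}}$, nearby cycles compute the generic cohomology:
\begin{equation}\label{eq:nearby}
H^i(X_{\bar\eta},k)=H^i(\bar X,R\Psi k).
\end{equation}
This is proper base change in the first case, and \cite[Corollary 5.20]{LS} in the second. By strong approximation, $J$ acts trivially on $\pi_0(X_{\bar\eta})$, so
\begin{equation}\label{eq:H0}
H^0(X_{\bar\eta},k)^\flat=0.
\end{equation}

\subsubsection{Restriction to curves}

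\begin{lem}\label{lem:lefschetz}
The restriction map $H^i(\bar X_m,k)\to H^i(C_m,k)$ is bijective for $i=0$ and injective for $i=1$.
\end{lem}

\begin{proof}
Push the constant sheaf forward from $\bar X_m$ to $\bar X_0$. By (G2), its restriction $\mathcal L$ to $\bar X^{(h)}$ is locally constant. Let $j$ be the inclusion of this stratum. It suffices to show that $H^i(\bar X_0,j_!\mathcal L)=0$ for $i<h$.

If $\bar X^{\le h}$ is projective, this group is $H^i_c(\bar X^{(h)},\mathcal L)$. It vanishes by Poincar\'e duality and Artin's theorem, since $\bar X^{(h)}$ is smooth and affine of dimension $h$. The remaining case is $h=n-1$ with $X_0$ not proper. The boundary is disjoint from $\bar X^{\le n-2}$, so our group is dual to $H^{2h-i}(U^*,j'_!\mathcal L^\vee)$, where $j':\bar X^{(h)}\to U^*$ is the inclusion. This vanishes because $U^*$ is affine.
\end{proof}

For nonempty $A\subset\{1,\dots,n\}$, put $Z_A=\bigcap_{i\in A}Z_i$. It is smooth of pure dimension $n-|A|$, and finite over $\bar X^{\le n-|A|}$.

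\begin{lem}\label{lem:connected}
We have $H^0(C_{m,x},k)^\flat=0$ for all $m$ and $x$, and $H^0(Z_A,k)^\flat=0$ for $2\le|A|\le n-1$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:lefschetz}, \eqref{eq:nearby} and \eqref{eq:H0}, we have $H^0(C_0,k)^\flat=0$.

Let $Z$ be either $C_{m,x}$, or $Z_A$ with $|A|=n-1$. Then $Z\to C_0$ is finite and surjective, with one point above each point of $S$. The curve $Z\setminus S$ is affine of pure dimension one, so every connected component of $Z$ meets $S$. If two points of $S$ lie on one irreducible component of $C_0$, then they lie on any irreducible component of $Z$ above it. Moreover, distinct irreducible components of $C_0$ meet only in $S$. Hence $\pi_0(Z)\to\pi_0(C_0)$ is bijective, and $H^0(Z,k)^\flat=0$.

Now let $2\le|A|<n-1$. A connected component of $Z_A$ is projective of positive dimension. So it does not lie in the preimage of the affine stratum $\bar X^{(n-|A|)}$. It therefore contains a component of $Z_{A\cup\{i\}}$ for some $i\notin A$. Thus $H^0(Z_A,k)$ embeds in $\bigoplus_{i\notin A}H^0(Z_{A\cup\{i\}},k)$, and we conclude by descending induction.
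\end{proof}

Let $H_s$, $H_\eta$ and $H_C$ be the direct limits, over $K$ and $m$, of $H^1(\bar X_m,k)$, $H^1(X_{m,\bar\eta},k)$ and $H^1(C_m,k)$ respectively.

\begin{lem}\label{lem:sp}
The specialization map $H_s^\flat\to H_\eta^\flat$ is injective. Its image contains every vector fixed by the Iwahori subgroup of $\GL_n(L)$.
\end{lem}

\begin{proof}
Work over the strict henselization of $\fo$. Let $i$ and $j$ be the inclusions of the special and generic fibers of $X_m$, and let $\mathcal I$ be the inertia group. As $X_m$ is normal, $j_*k=k$. Hence $H^1(\bar X_m,k)$ embeds in $H^1(\bar X_m,i^*Rj_*k)$. By \eqref{eq:nearby},
\[ R\Gamma(\bar X_m,i^*Rj_*k)=R\Gamma(\mathcal I,R\Gamma(X_{m,\bar\eta},k)). \]
So the kernel of specialization embeds in $H^1(\mathcal I,H^0(X_{m,\bar\eta},k))$. Injectivity now follows from \eqref{eq:H0}.

By Hochschild--Serre and \eqref{eq:H0}, an Iwahori-fixed vector of $H_\eta^\flat$ comes from $H^1(X_{\mathrm{Iw},\bar\eta},k)^\flat$ for some $K$. Since $X_{\mathrm{Iw}}$ is strictly semistable, we have an exact sequence
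\[ 0\to H^1(\bar X_{\mathrm{Iw}},k)\to H^1(X_{\mathrm{Iw},\bar\eta},k)\to H^0(\bar X_{\mathrm{Iw}},R^1\Psi k), \]
and $R^1\Psi k(1)$ is the cokernel of the diagonal map $k\to\bigoplus_i k_{Z_i}$ \cite{RZ1}. Taking differences of coordinates embeds this cokernel in $\bigoplus_{|A|=2}k_{Z_A}$. By Lemma \ref{lem:connected}, the last term of the sequence has trivial $\flat$-part.
\end{proof}

\subsubsection{Proof of Proposition \ref{prop:ss}}
Let $w\mid v$ be the place for which $V_w$ is the representation $V$ of $G_v$ in (G3). Put $\Pi=\pi_w\otimes\Pi_T$, and let $\varphi:\Pi\to H(G,k)$ be an equivariant map whose image is not fixed pointwise by $G_{v_0}$.

We first extend $\varphi$ from one connected component to the Shimura variety. Choose a compact open subgroup $\tilde K$ of the finite adelic points of $\tilde G$ which is a product of local subgroups and contains $\GL_n(\fo)\times\Z_p^\times$. Take it so small elsewhere that, for $\mathcal U=G(\A_f)\tilde K$, we have $\tilde G(\Q)\cap\mathcal U=G(F)$. We also require that the part of $\tilde K\cap G(\A_f)$ away from $T\cup\{v\}$ fixes the image of $\varphi$.

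Then $G(F)\backslash(\B\times\mathcal U)$ is open and closed in the Shimura variety of infinite level. Its $H^1$ is the smooth induction of $H(G,k)$ from $G(\A_f)$ to $\mathcal U$. The group $\tilde K$ acts on $\Pi$ through its components at $T\cup\{v\}$, and we define
\[ \Phi(f)(g\kappa)=g\cdot\varphi(\kappa f)\qquad(f\in\Pi,\ g\in G(\A_f),\ \kappa\in\tilde K). \]
This is well defined by our choice of $\tilde K$. Extend it by zero, and compose with $1-e_J$ for a suitable $J$. We obtain a nonzero map $\Phi:\Pi\to H_\eta^\flat$ which is equivariant for $G_v$, $\GL_n(\fo)$ and $G_T$.

By Lemma \ref{lem:local}(a), $\Pi$ is generated under $G_v$ by Iwahori-fixed vectors. So by Lemma \ref{lem:sp}, $\Phi$ takes values in $H_s^\flat$. By Lemma \ref{lem:lefschetz}, restriction to the curves gives a nonzero equivariant map
\[ \Phi_C:\Pi\to H_C^\flat. \]

By (G3), there is an exact sequence of sheaves on $C_m$,
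\[ 0\to k\to\bigoplus_{x\in\PP_m}k_{C_{m,x}}\to(k^{\PP_m}/k)\otimes k_S\to0. \]
Taking cohomology and using Lemma \ref{lem:connected}, we obtain an exact sequence
\begin{equation}\label{eq:graph}
0\to(k^{\PP_m}/k)\otimes H^0(S,k)^\flat\to H^1(C_m,k)^\flat\to\bigoplus_{x\in\PP_m}H^1(C_{m,x},k)^\flat.
\end{equation}

Fix $x\in\PP(V)$, and compose $\Phi_C$ with restriction to $\varinjlim H^1(C_{m,x},k)$. By (G4) the composite is $P_x$-invariant, so it is zero by Lemma \ref{lem:local}(b). Thus a given class in the image of $\Phi_C$ vanishes on $C_{m,x}$ at some finite level depending on $x$. This is an open condition on $x$ and $\PP(V)$ is compact, so one level works for all $x$. Passing to the limit in \eqref{eq:graph}, we see that $\Phi_C$ is a nonzero $G_T$-map
\[ \pi_w\otimes\Pi_T\to\pi_w\otimes C^\infty(S_\infty,k)^\flat. \]
Evaluate it on a suitable vector of $\pi_w$, and then apply a suitable linear form on $\pi_w$. This gives a nonzero $G_T$-map $\Pi_T\to C^\infty(S_\infty,k)^\flat$. It remains nonzero on some $G(\A_f^v)$-orbit. By (G6), we obtain a nonzero $G_T$-map $\Pi_T\to H(G',k)^\flat$. \qed

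\section{Congruence kernels}\label{sec:main}

We now combine the results of the last two sections.

\begin{thm}\label{thm:main}
Let $n\ge4$, $E=E_0F$, and let $G=\SU(D,*)$ be hyperbolic. Suppose that every nonzero local invariant of $D$ is $\pm1/n$, and that the residue characteristic of every $v\in\Ram(G)$ splits in $E_0$. Let $\ell$ be a prime not dividing
\[ \prod_{v\in\Ram(G)}q_v(q_v^n-1). \]
\begin{enumerate}
\item[(i)] The group $C(G)$ surjects onto an infinite product of copies of $\Z/\ell\Z$.
\item[(ii)] Let $v_0$ be a split place whose residue characteristic divides neither $\ell$ nor any $q_v$ with $v\in\Ram(G)$. Then there are $c>0$ and a congruence subgroup $\Gamma$ whose subgroups $\Gamma_m$ of principal level $v_0^m$ satisfy
\[ \dim H^1(\Gamma_m,\F_\ell)\ge c\,[\Gamma:\Gamma_m]^{1/(n+1)} \]
for large $m$.
\end{enumerate}
\end{thm}

If $F=\Q$, the splitting hypothesis is automatic, so this contains Theorem A.

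\begin{proof}
Fix $v_0$ as in (ii), and write $\Ram(G)=\{v_1,\dots,v_s\}$. By Lemma \ref{lem:forms}, there are groups
\[ G^{(0)},\ G^{(1)},\ \dots,\ G^{(s)}=G \]
such that $G^{(i)}$ is a switch of $G^{(i-1)}$ at $v_i$. They alternate between definite and hyperbolic, and $\Ram(G^{(0)})=\emptyset$. Let $w_i\mid v_i$ be the place attached to the $i$-th switch by Proposition \ref{prop:drinfeld} or Proposition \ref{prop:ss}.

By Proposition \ref{prop:seed}, $G^{(0)}$ carries $\pi_{w_1}\otimes\cdots\otimes\pi_{w_s}$. By induction, $G^{(i)}$ carries $\pi_{w_{i+1}}\otimes\cdots\otimes\pi_{w_s}$. For $i=s$, this says that $G_{v_0}\simeq\SL_n(F_{v_0})$ acts nontrivially on $H(G,k)$.

A finite-dimensional smooth representation of $\SL_n(F_{v_0})$ has open kernel, and so is trivial. Hence $H(G,k)$ is infinite-dimensional, and (i) follows from \eqref{eq:kernel}.

For (ii), choose a class not fixed by $G_{v_0}$, and a level $K^{v_0}$ away from $v_0$ at which it is defined. Then
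\[ W=\varinjlim_m H_{K(m)K^{v_0}}(G,k) \]
is a smooth representation on which $G_{v_0}$ acts nontrivially. Put $\Gamma=\Gamma_{K(0)K^{v_0}}$ and $\Gamma_m=\Gamma_{K(m)K^{v_0}}$. For $m\ge1$ the group $K(m)$ is pro-$p_0$, so $W^{K(m)}=H^1(\Gamma_m,k)$. Since $[\Gamma:\Gamma_m]\le q_{v_0}^{m(n^2-1)}$, the estimate follows from Lemma \ref{lem:growth}.
\end{proof}

\begin{rem}
The parity of $s$ decides which theta series we start from. If $s$ is odd, they are algebraic modular forms on a definite unitary group. If $s$ is even, they are Kazhdan's classes on a ball quotient. In either case the reduction mod $\ell$ is essential, since the character $\eta_v$ in \eqref{eq:eta} has absolute value $|\cdot|^{-n/2}$ and is never trivial in characteristic zero.
\end{rem}

\end{document}
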